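\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
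\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fB}{\mathfrak B}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Ovir}{\widehat{\mathcal O}^{\mathrm{vir}}}
\newcommand{\Mbar}{\overline M}
\newcommand{\Jbar}{\overline J}
\newcommand{\tC}{\widetilde C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\title{BPS polynomials and K-theoretic refined BPS invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arg\"uz and Bousseau conjectured that the BPS polynomials of a surface $S$, defined from the higher genus Gromov--Witten theory of $S\times\PP^1$, are the K-theoretic refined genus $0$ BPS invariants of the Calabi--Yau $3$-fold $K_S$ with point insertions. We prove this conjecture for every smooth projective surface. The proof expresses both invariants through the same cycles over Severi varieties. It relies on a generic vanishing theorem for the twisted virtual structure sheaf.
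\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The count of rational curves through points of a smooth projective surface $S$ over $\CC$ has two natural $q$-analogues. The first one, the BPS polynomial of Arg\"uz and Bousseau \cite{AB}, counts curves of all genera in $S\times\PP^1$, and $q$ keeps track of the genus. The second one is an equivariant Euler characteristic of a moduli space of sheaves on the total space $K_S$ of the canonical bundle, and $q$ is the weight of the action on the fibers. Motivated by the refined topological string on $K_S\times\CC^2$, Arg\"uz and Bousseau conjectured that the two agree \cite[Conjecture E]{AB}.

We prove this conjecture with no assumption on $S$. When $-K_S$ is not positive, the moduli space of sheaves can be singular and non-compact, and its fixed locus can contain sheaves on thickenings of $S$. We do not compute the contributions of these sheaves. Instead, we twist by unitary flat line bundles on the supporting curves, and show that this removes all non-integral curves from both sides. The remaining comparison is local, and reduces to a calculation for nodal curves.

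\subsection{BPS polynomials}
Throughout the paper, $\beta\in H_2(S,\ZZ)$ is a class such that
\[ m:=-1-K_S\cdot\beta\geq 0, \]
and $g=1+\frac12\beta\cdot(\beta+K_S)$ is its arithmetic genus. Let $\EE$ be the Hodge bundle. For $\gamma\geq0$, set
\[ GW_{\gamma,\beta}^S=\int_{[\Mbar_{\gamma,m}(S,\beta)]^{\vir}} e(\EE^\vee)\prod_{i=1}^m \mathrm{ev}_i^*(\mathrm{pt}),
\qquad e(\EE^\vee)=(-1)^\gamma\lambda_\gamma . \]
These are Gromov--Witten invariants of $S\times\PP^1$ \cite[\S3.2]{AB}. The BPS invariants and the BPS polynomial are defined by
\begin{align}
\sum_{\gamma\ge0} GW^S_{\gamma,\beta}\,u^{2\gamma-1+m}&=\sum_{h\geq0}BPS^S_{h,\beta}\,\bigl(2\sin(u/2)\bigr)^{2h-1+m},\label{eq_bps}\\
BPS^S_\beta(q)&=\sum_{h\geq 0}BPS^S_{h,\beta}\,(-1)^h(q-2+q^{-1})^h.\nonumber
\end{align}

\subsection{BPS polynomials and K-theoretic refined BPS invariants}
Let $M$ be the moduli space of compactly supported stable one-dimensional sheaves on $K_S$, of class $\beta$ and Euler characteristic $1$. Let $\Ovir$ be its twisted virtual structure sheaf \cite{NO}. The K-theoretic refined genus $0$ BPS invariant with $m$ point insertions is
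\[ \Omega^{K_S}_\beta(q)=\chi_q\bigl(M,\Ovir\otimes\tau(p_1)\otimes\dots\otimes\tau(p_m)\bigr). \]
Here $\tau(p)$ is the K-theory class of the divisor of sheaves whose support meets the fiber over $p\in S$, divided by $q^{1/2}-q^{-1/2}$. The insertion is not written out in \cite{AB}, and we will see that only its leading term matters; see \S\ref{sec_def}. The invariant is defined by localization, so a priori it is a rational function of $q^{1/2}$. Our main result is the following.

\begin{mainthm}\label{thm_A}
For every smooth projective surface $S$ and every $\beta\in H_2(S,\ZZ)$ with $m\geq0$, we have
\[ BPS^S_\beta(q)=\Omega_\beta^{K_S}(q). \]
\end{mainthm}

\subsubsection{The del Pezzo case}
For a smooth projective variety $Z$, write $\chi_{-q}(Z)=\sum_p(-q)^p\chi(Z,\Omega^p_Z)$ for its Hirzebruch genus. If $S$ is a del Pezzo surface, then $M$ is smooth and projective, and it maps to the linear system $|\beta|$.

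\begin{maincor}\label{cor_B}
Let $S$ be a del Pezzo surface, and let $Z_\beta\subset M$ be the preimage of a general linear subspace of codimension $m$ in $|\beta|$. Then
\[ BPS^S_\beta(q)=q^{-g}\chi_{-q}(Z_\beta). \]
\end{maincor}

Together with \cite[Theorem A]{AB}, this identifies the genus $0$ Block--G\"ottsche polynomials of toric del Pezzo surfaces with normalized Hirzebruch genera.

\subsubsection{The general case}
We reduce Theorem \ref{thm_A} to $\PP^1\times\PP^1$ and to the blow-ups of $\PP^2$ at any number of very general points of a smooth cubic. We call these surfaces \emph{admissible}. For such a surface, the spaces $H^1(C,\cO_C)$ form a vector bundle $\fp$ over $|\beta|$. The classes which vanish on the normalization of $C$, for $C$ integral of geometric genus $h$, sweep out a cycle $\Lambda_h$ in $\fp$. In \S\ref{sec_severi}, we define an integer $n_h$ by intersecting $\Lambda_h$ with a perturbation of the zero section over a linear subspace of codimension $m$. Theorems \ref{thm_gw} and \ref{thm_sheaf} then give the following.

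\begin{mainthm}\label{thm_C}
If $S$ is admissible, then
\[ BPS^S_{h,\beta}=n_h\quad\text{for all } h,\qquad\text{and}\qquad
\Omega_\beta^{K_S}(q)=\sum_{h\geq 0} n_h(-1)^h(q-2+q^{-1})^h. \]
\end{mainthm}

For the first equality, we use the perturbation to localize the Euler class $e(\EE^\vee)$. For the second, we view $\Omega_\beta^{K_S}(q)$ as an invariant of the restriction to the zero section of a Fourier transform of $\Ovir$, which lives on $\fp$. Using Hodge modules, we show in Theorem \ref{thm_vanishing} that the perturbed section avoids the support of this transform over all non-integral curves. Over integral curves, the cycle of the transform is an explicit combination of the $\Lambda_h$.

\subsection{Related works}
The relation between genus $0$ curve counts and sheaves of Euler characteristic $1$ goes back to Katz \cite{Katz}. G\"ottsche and Shende \cite{GS} proposed to refine curve counts by Hirzebruch genera, and Afgani \cite{Af} studied K-theoretic point insertions for stable pairs on $K_S$. Without point insertions, Bousseau \cite{BouT} proved a correspondence between sheaves on $\PP^2$ and higher genus invariants relative to a cubic. Brini and Schuler \cite{BS} related it to their refined Gromov--Witten theory. See \cite{Zhao} for recent work on local del Pezzo surfaces.

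The closest work in method is that of Maulik, Shen and Yin \cite{MSY}. They study Fourier transforms of the bundles $\Omega^p$ on a Lagrangian fibration with integral fibers, and bound their supports near the zero section by the affine parts of the Picard groups. Both their work and \S\ref{sec_integral} build on results of Arinkin \cite{Ar}. Our use of Hodge modules for generic vanishing follows the approach of \cite{PS,PPS}. Lemma \ref{lem_hodge} is a variant of the comparison between twisted de Rham complexes and vanishing cycles \cite{SS}. The idea of discarding curves of positive genus through the action of their Jacobians comes from Euler characteristic calculations, as in \cite{Bea}.

\section{K-theoretic refined BPS invariants}

In this section, we fix our conventions for $\Omega_\beta^{K_S}(q)$. We then reduce Theorem \ref{thm_A} to admissible surfaces.

\subsection{Counting sheaves on the canonical bundle}\label{sec_def}
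We view points of $M$ as Higgs sheaves $(F,\varphi)$, where $F$ is a pure one-dimensional sheaf on $S$ of class $\beta$ with $\chi(F)=1$, and $\varphi:F\to F\otimes K_S$. Stability means that every proper $\varphi$-invariant subsheaf has $\chi\leq0$. In particular, it does not depend on a polarization. The scheme $M$ is quasi-projective, and there is a universal sheaf $\FF$ on $S\times M$. The group $\CC^*$ scales $\varphi$, with weight $q$. The locus $N\subset M$ where $\varphi$ is nilpotent is projective and contains the fixed locus. The symmetric obstruction theory of $M$ has class
\begin{equation}\label{eq_Tvir}
T^{\vir}=T-q\,T^\vee,\qquad T=\cO_M-R\Hom_S(\FF,\FF).
\end{equation}

For $p\in S$, the line bundle $\cH_p=\det(\FF|^L_{p\times M})$ has a canonical section, which vanishes where the support of $F$ contains $p$. We put $\eta=c_1(\cH_p)$ and
\[ \tau(p)=\frac{1-\cH_p^{-1}}{q^{1/2}-q^{-1/2}}. \]
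We will only use that $\ch\tau(p)$ is a power series in $\eta$ of the form
\begin{equation}\label{eq_tau}
\ch\tau(p)=\frac{\eta}{q^{1/2}-q^{-1/2}}+O(\eta^2).
\end{equation}
Thus Theorem \ref{thm_A} holds for every insertion of this form.

By virtual localization and Riemann--Roch, $\Omega_\beta^{K_S}(q)$ is the integral over $[M^{\CC^*}]^{\vir}$ of an expression in $\eta$ and the equivariant Chern classes of $T^{\vir}$, and it is deformation invariant \cite{NO,Th}. By Siebert's formula \cite{Si}, a virtual class depends only on the underlying scheme and on the K-theory class of the obstruction theory. Hence we may compute with any equivariant obstruction theory of class \eqref{eq_Tvir}.

On an open set where $\varphi=0$ and $\Ext^2(F,F)=0$, the scheme $M$ is smooth of dimension $\beta^2+1=2g+m$. There we have
\begin{equation}\label{eq_smooth}
\Ovir=(-1)^m q^{-g-m/2}\,\lambda_{-q}\Omega_M,\qquad \lambda_{-q}\Omega_M:=\sum_p(-q)^p\,\Omega^p_M.
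\end{equation}

\subsection{Reduction to admissible surfaces}

\begin{lemma}\label{lem_exc}
Theorem \ref{thm_A} holds if $\beta\cdot E<0$ for some $(-1)$-curve $E\subset S$.
\end{lemma}

\begin{proof}
If $\beta=E$, then $M$ is a reduced point and $BPS^S_\beta(q)=1$ by \cite[\S3.2]{AB}. Assume that $\beta\neq E$. We show that both sides vanish.

Let $(F,\varphi)\in M$. Since $\chi(\cO_E,F)=-\beta\cdot E>0$, Serre duality gives a nonzero map $\cO_E\to F$ or $F\to\cO_E(-1)$. In the first case, the Higgs subsheaf generated by the image is a quotient of $\bigoplus_{j\geq0}\cO_E(j)$. It is a globally generated bundle on $E$, so its Euler characteristic is at least its rank. By stability, it equals $F$ and has rank one, and so $\beta=E$. In the second case, we obtain a nonzero Higgs quotient of $F$ contained in $\prod_{j\geq0}\cO_E(-1-j)$. It has $\chi\leq 0$, which contradicts stability. Hence $M$ is empty.

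On the Gromov--Witten side, we use a standard dimension count. Degenerate $S$ to the normal cone of $E$, keeping the point insertions on $S$. The other component is the blow-up of $\PP^2$ at a point, with exceptional curve $E_0$, glued along a line $\ell$. The class $\lambda_\gamma$ vanishes on graphs with cycles and splits over the vertices of trees \cite[Lemmas 7--8]{Bou}. Since $\beta\cdot E<0$, every term of the degeneration formula \cite{Li} has a vertex of class $k\ell-aE_0$ with $k\geq 0$ and $a<0$. If this vertex has $s$ contact points, its virtual dimension after inserting the top $\lambda$-class is $2k-a-1+s$. The gluing conditions have codimension at most $s$, so a nonzero term has $k=0$ and $a=-1$. The vertex then has no contact points, and connectedness gives $\beta=E$.
\end{proof}

\begin{proposition}\label{prop_reduction}
Theorem \ref{thm_A} holds for non-rational surfaces. For rational surfaces, it follows from the case of admissible surfaces.
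\end{proposition}

\begin{proof}
Every rational surface is connected to an admissible one by smooth projective families, which proves the second statement. For the first, we may assume that $\beta$ is effective and, after a deformation, that $S$ is the blow-up of a minimal surface $S_0$ at distinct general points. If $K_{S_0}$ is nef, then $K_S\cdot\beta<0$ forces $\beta\cdot E<0$ for one of the exceptional curves, and Lemma \ref{lem_exc} applies. Otherwise, there is a ruling $\rho:S\to\Sigma$ over a curve of positive genus. Let $f$ be the fiber class.

Suppose that $\beta\cdot f>0$. A nonzero class in $H^1(\Sigma,\cO)$ pulls back to a nowhere vanishing section of $\EE^\vee$, so $BPS^S_\beta(q)=0$. Tensoring by $L\in\Pic^0(\Sigma)$ multiplies $\det R\rho_*F$ by $L^{\beta\cdot f}$. Therefore, if $M_0\subset M$ is a fiber of this determinant map, then $\Pic^0(\Sigma)\times M_0\to M$ is a $\CC^*$-equivariant finite \'etale cover. On this cover, $T^{\vir}$ and $\cH_p$ are pulled back from $M_0$. By Siebert's formula, so is the virtual class of the fixed locus. Hence $\Omega^{K_S}_\beta(q)=0$.

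Suppose that $\beta\cdot f=0$. Every singular fiber consists of two $(-1)$-curves, so by Lemma \ref{lem_exc} we may assume that $\beta=kf$. Then $m=2k-1$. Images of stable maps and supports of stable sheaves are connected, so they do not contain two points of distinct fibers. Thus both sides vanish for $k\geq2$. For $k=1$, we have $M\simeq\Sigma$ and $\int_M\eta=1$, so $\Omega^{K_S}_\beta(q)=1$ by \eqref{eq_smooth}. The only curve through a general point is a smooth fiber, and $BPS^S_\beta(q)=1$ by Pandharipande's formula \eqref{eq_pand} below.
\end{proof}

\section{Severi cycles}\label{sec_severi}

From now until \S\ref{sec_end}, the surface $S$ is admissible and $\beta$ is effective. In this section, we define the cycles $\Lambda_h$ and the integers $n_h$.

\subsection{Curves in the linear system}
Let $B=|\beta|$, and let $\cC\to B$ be the universal curve, with fibers $C_b$. Let $B^\circ\subset B$ be the open set of integral curves. We write $\tC_b$ for the normalization of $(C_b)_{\mathrm{red}}$, and $h(b)$ for the sum of the genera of its components. The Fitting support defines a map $\pi:M\to B$ with $\cH_p=\pi^*\cO_B(1)$, and we also denote $c_1(\cO_B(1))$ by $\eta$.

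The resolution of $\cO_\cC$ on $S\times B$ shows that its direct images on $B$ are sums of copies of $\cO_B$ and $\cO_B(-1)$, and commute with base change. In particular,
\[ \fp=H^2(S,\cO(-\beta))\otimes\cO_B(-1) \]
is a vector bundle with fibers $\fp_b=H^1(C_b,\cO)$. We use the same letter for its total space, and define
\[ \Lambda=\bigcup_{b\in B}\Lambda_b\subset\fp,\qquad \Lambda_b=\ker\bigl(H^1(C_b,\cO)\to H^1(\tC_b,\cO)\bigr). \]
If $B^\circ\neq\emptyset$, then $\fp$ has rank $g$. In this case $\dim B=g+m$, because $\cO_C(C)$ has degree $2g-1+m$ and so is non-special for integral $C\in B$.

If $S$ is a blow-up of $\PP^2$, let $D$ be the strict transform of the cubic. The restriction $\Pic S\to\Pic D$ is injective, so every integral curve $C\neq D$ satisfies $-K_S\cdot C\geq1$. If $D^2\leq0$, let $B_D\subset B\setminus B^\circ$ be the locus of curves containing $D$. In all other cases, put $B_D=\emptyset$. Thus, for $b\notin B_D$, all components of $C_b$ have positive anticanonical degree.

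\begin{lemma}\label{lem_dim}
Let $V\subset B\setminus B_D$ be irreducible and locally closed, with $h(b)=h$ on $V$. Then $\dim V\leq h+m$, and the inequality is strict if $V\cap B^\circ=\emptyset$.
\end{lemma}

\begin{proof}
Write the general curve of $V$ as $\sum k_iC_i$. Let $h_i$ be the geometric genus of $C_i$, and $\ell_i=-K_S\cdot C_i\geq1$. The tangent space to the family of the curves $C_i$ at a general point injects into the space of sections of the normal sheaf of $\tC_i\to S$ modulo torsion \cite[\S3B]{HM}. This quotient is contained in a line bundle of degree $2h_i-2+\ell_i$, which is non-special. Hence $\dim V\leq\sum(h_i-1+\ell_i)$. Finally, $\sum(\ell_i-1)\leq\sum k_i\ell_i-1=m$, with equality only for an integral curve.
\end{proof}

Let $V_h$ be the moduli space of maps from smooth connected curves of genus $h$ to $S$ which are birational onto a curve of $B^\circ$. Its virtual dimension is $h+m$. By Lemma \ref{lem_dim}, it is a local complete intersection of this dimension, and so its virtual class is its fundamental class. We do not assume that it is reduced.

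For an irreducible component $\alpha$ of $V_h$, let $\mu_\alpha$ be its multiplicity. Over a dense open subset of the image of $\alpha$ in $B$, the spaces $\Lambda_b$ form a vector bundle of rank $g-h$. Let $\Lambda(\alpha)$ be its closure in $\fp|_{B^\circ}$. It is contained in $\Lambda$, because a family of normalizations has a stable limit $f$ and the condition $f^*\xi=0$ is closed. The $\Lambda(\alpha)$ have dimension $g+m$, and the rest of $\Lambda|_{B^\circ}$ has smaller dimension.

\begin{definition}
The \emph{Severi cycle} of genus $h$ is $\Lambda_h=\sum_\alpha\mu_\alpha[\Lambda(\alpha)]$, where $\alpha$ runs over the irreducible components of $V_h$.
\end{definition}

\subsection{A real perturbation of the zero section}
Fix a general linear subspace $B'\subset B$ of codimension $m$. Every class in $H^1(C_b,\RR)$ extends to $\cC_U$, for a small analytic neighborhood $U$ of $b$. A \emph{real section} over $B'$ is a family of classes $\theta(b)\in H^1(C_b,\RR)$ which is locally a linear combination of classes in $H^1(\cC_U,\RR)$ with smooth coefficients. We write $\tilde\theta(b)$ for the pullback of $\theta(b)$ to $\tC_b$.

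Define $\langle\theta,a\rangle=\int_{[C_b]}\theta\cup a$, where the components of $C_b$ are counted with their multiplicities. Since $H^1(C_b,\ZZ)\to H^1(\tC_b,\ZZ)$ is surjective, we have
\begin{equation}\label{eq_pairing}
\tilde\theta(b)\neq0\iff\langle\theta(b),a\rangle\neq0\ \text{ for some }a\in H^1(C_b,\ZZ).
\end{equation}
The pairing of two classes on $\cC_U$ is constant in $b$, so this condition is open.

\begin{lemma}\label{lem_perturb}
There is a real section $\theta$ such that $\tilde\theta(b)\neq0$ for all $b\in B'\setminus B^\circ$.
\end{lemma}

\begin{proof}
If $B_D\neq\emptyset$, fix a nonzero class in $H^1(D,\RR)$. Near each point of $B_D$, it is the restriction of a class on $\cC_U$. A partition of unity then gives a real section which has the required property on $B'\cap B_D$.

Stratify $B\setminus(B^\circ\cup B_D)$ so that the curves $\tC_b$ form a smooth family over each stratum. We treat the induced strata of $B'$ in order of increasing dimension. On a stratum $V$ of $B'$ where $h(b)=h$, the family $\tilde\theta$ is a section of a real vector bundle of rank $2h$. By Lemma \ref{lem_dim}, $\dim_\RR V<2h$. By induction and openness, the zeros of $\tilde\theta$ form a compact subset of $V$. Finitely many real sections, supported away from the closed set already treated, span the bundle along this subset. By Sard's theorem, adding a small general combination of them removes all zeros on $V$.
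\end{proof}

Fix such a section $\theta$. Let $\sigma:B'\to\fp$ be its image under $H^1(C_b,\RR)\to H^1(C_b,\cO)$. By Hodge theory on $\tC_b$, we have $\sigma(b)\in\Lambda$ if and only if $\tilde\theta(b)=0$. Thus $\sigma^{-1}(\Lambda)$ is a compact subset of $B^\circ$. We fix an open neighborhood $O\subset B'$ of this subset, with closure in $B^\circ$.

\begin{definition}
We set $n_h=\sigma\cdot\Lambda_h\in\ZZ$, the topological intersection number of $\sigma(B')$ with $\Lambda_h$. If $B^\circ=\emptyset$, all the $n_h$ are zero.
\end{definition}

As $\Lambda$ is a cone, $n_h$ does not change if we replace $\sigma$ by $\varepsilon\sigma$ with $\varepsilon>0$.

\subsection{Lifting curves to affine bundles}
A class $\xi\in H^1(C_b,\cO)$ defines a $\mathbb G_a$-torsor $X_\xi\to C_b$. A map $f:\Sigma\to C_b$ lifts to $X_\xi$ if and only if $f^*\xi=0$. The next lemma lets us avoid any assumption on the singularities of the general curve of a component of $V_h$.

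\begin{lemma}\label{lem_lift}
Let $b\in B^\circ$, and let $\xi\in\Lambda_b$ be general. Let $\tilde f:\Sigma\to X_\xi$ lift a stable map of degree one onto $C_b$. Then $\tilde f$ is a contraction $\Sigma\to\tC_b$ followed by an embedding. Moreover, every small deformation of $\tilde f$, in any quasi-projective scheme containing $X_\xi$, factors uniquely as a contraction onto a family of smooth curves of genus $h(b)$ followed by a family of embeddings.
\end{lemma}

\begin{proof}
Let $\nu:\tC_b\to C_b$ be the normalization. We have $\Lambda_b=H^0(\nu_*\cO/\cO)$, so $\xi$ is represented by a germ of function $w$ on $\tC_b$ at the preimages of the singular points. Locally, the lift of $\nu$ is $(\nu,w)$. A general $w$ separates these preimages and has nonzero derivative there, so the lift is an embedding. Hence the non-contracted component of $\Sigma$ is $\tC_b$, and each connected component of the contracted locus meets it in one point.

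Consider a deformation over an Artinian ring $R$. Near the image of a contracted curve, choose a function $z$ on the target which restricts to a coordinate on $\tC_b$. It maps a neighborhood of the contracted curve properly to the product of a disk with $\operatorname{Spec}R$. The map $\cO\to z_*\cO_\Sigma$ is an isomorphism on the closed fiber. It is therefore an isomorphism over $R$, by flatness and induction on the length of $R$. Thus all other coordinates of the deformed map are functions of $z$, which gives the factorization.
\end{proof}

\section{BPS invariants from Severi cycles}

In this section, we prove the first half of Theorem \ref{thm_C}. We use the following result of Pandharipande \cite{Pa}. Let $\tC$ be a smooth curve of genus $h$, and let $\mathcal N$ be a rank two bundle on $\tC$ of degree at least $2h-2$. On the space $\Mbar_\gamma(\tC,1)$ of stable maps $p:\Sigma\to\tC$ of degree one, let $\mathrm{Ob}$ be the bundle with fiber $H^0(\tC,R^1p_*\cO_\Sigma\otimes\mathcal N)$. Then
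\begin{equation}\label{eq_pand}
\sum_{\gamma\geq h}u^{2\gamma-2h}\int_{[\Mbar_\gamma(\tC,1)]^{\vir}}e(\mathrm{Ob})=\left(\frac{\sin(u/2)}{u/2}\right)^{\deg\mathcal N}.
\end{equation}
We denote this integral by $c_{\gamma,h}$ when $\deg\mathcal N=2h-1+m$, and put $c_{\gamma,h}=0$ for $\gamma<h$.

\begin{theorem}\label{thm_gw}
For every $h$, we have $BPS^S_{h,\beta}=n_h$.
\end{theorem}

\begin{proof}
Let $\rho:\Mbar_\gamma(S,\beta)\to B$ send a stable map to its image divisor. Passing through a point is a hyperplane condition on $B$, so
\[ GW^S_{\gamma,\beta}=\int_{[\Mbar_\gamma(S,\beta)]^{\vir}}e(\EE^\vee)\,\rho^*\eta^m. \]
Over the reduced moduli space, the universal map factors through $\cC$. Hence $(f,\xi)\mapsto f^*\xi$ is a section of $\EE^\vee$ on the total space of $\rho^*\fp$. Apply its localized Euler class to the pullback of the virtual class, and push forward to $\fp$. We obtain a cycle class $\Gamma_\gamma$ of dimension $\operatorname{rk}\fp+m$, supported on a closed subset of $\Lambda$. Its intersection number with the zero section over $B'$ is $GW^S_{\gamma,\beta}$. Since $\sigma$ is homotopic to the zero section,
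\[ GW^S_{\gamma,\beta}=\sigma\cdot\Gamma_\gamma . \]
The right-hand side only depends on the restriction of $\Gamma_\gamma$ over $B^\circ$. We claim that this restriction is $\sum_hc_{\gamma,h}\Lambda_h$. The theorem then follows by comparing \eqref{eq_bps} with \eqref{eq_pand}.

For dimension reasons, it suffices to compute the multiplicity of $\Gamma_\gamma$ at a general point $(b,\xi)$ of $\Lambda(\alpha)$, for a component $\alpha$ of $V_h$. Let $S^*$ be the complement in $S$ of a point outside $C_b$. As $S^*$ is not complete, $H^2(S^*,\cO(-C_b))=0$. So there is a subspace $\Xi\subset H^1(S^*,\cO)$ which maps isomorphically onto $\fp_b$. It trivializes $\fp$ near $b$, and it defines a $\mathbb G_a$-torsor $X\to S^*\times\Xi$, which is a family of $3$-folds over $\Xi$. Let
\[ \cZ_\gamma\subset\Mbar_\gamma(S^*,\beta)\times\Xi \]
be the zero scheme of the section $f^*\xi$ of $\EE^\vee$, with its induced obstruction theory. Near $b$, the class $\Gamma_\gamma$ is the pushforward of $[\cZ_\gamma]^{\vir}$.

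The stack $\cZ_\gamma$ parametrizes stable maps to the fibers of $X\to\Xi$, up to translation. Near its unique point over $(b,\xi)$, the space $\cZ_h$ is a vector bundle over $V_h$, and its fundamental cycle pushes forward to $\mu_\alpha[\Lambda(\alpha)]$. By Lemma \ref{lem_lift}, near its fiber over $(b,\xi)$, the stack $\cZ_\gamma$ is the space of genus $\gamma$ stable maps of degree one to the fibers of the universal curve over $\cZ_h$.

This description gives a second obstruction theory on $\cZ_\gamma$. In K-theory, the first one is obtained from it by adding the obstruction bundle $\mathrm{Ob}$, where $\mathcal N$ is the normal bundle of the lifted smooth curve in its $3$-fold. By Siebert's formula, the two virtual classes differ by the factor $e(\mathrm{Ob})$. Since $\deg\mathcal N=2h-2-K_S\cdot\beta=2h-1+m$, the pushforward of $[\cZ_\gamma]^{\vir}$ to $\cZ_h$ is $c_{\gamma,h}[\cZ_h]$. This proves the claim.
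\end{proof}

\section{Generic vanishing for the twisted virtual structure sheaf}

In \S\ref{sec_crit}, we express $\Ovir$ through vanishing cycles. We define its Fourier transform in \S\ref{sec_fourier}, and prove the vanishing theorem in \S\ref{sec_vanishing}.

\subsection{The twisted virtual structure sheaf and vanishing cycles}\label{sec_crit}
We first give a global version of the usual description of $M$ as a critical locus.

\begin{lemma}\label{lem_crit}
There are a smooth Deligne--Mumford stack $A$ of finite type with a $\CC^*$-action, and a function $W$ on $A$ which is homogeneous of degree one, such that $M=\mathrm{Crit}(W)$ and $T^{\vir}=(T_A-q\,T_A^\vee)|_M$.
\end{lemma}

\begin{proof}
The surface $S$ has a full strong exceptional collection with at most four blocks. On a blow-up of $\PP^2$, with line class $H$, we take $\cO;\ \cO(E_1),\dots,\cO(E_n);\ \cO(H);\ \cO(2H)$. On $\PP^1\times\PP^1$, we take $\cO;\ \cO(1,0),\cO(0,1);\ \cO(1,1)$. Its endomorphism algebra is $R=R_0\oplus\mathfrak r$, where $R_0$ is semisimple and $\mathfrak r^{\otimes4}=0$, tensor products being taken over $R_0$. The sheaves $F$ occurring in $M$ form a bounded family. After a fixed sufficiently ample twist, the equivalence $D^b(S)\simeq D^b(R)$ sends them to $R$-module structures on a fixed $R_0$-module $V$.

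Consider the dg algebra $L^k=\Hom_{R_0}(\mathfrak r^{\otimes k}\otimes V,V)$, which vanishes for $k\geq4$. Module structures are the zeros of the map $s:L^1\to L^2$, $s(x)=dx+x^2$. At such a point, the differential $d_x=d+[x,\cdot]$ computes $\Ext^\bullet_R(V,V)$. For a sheaf on $S$, the group $\Ext^3$ vanishes, so $d_x:L^2\to L^3$ is surjective. On the open subset of $L^1$ where this map is surjective, its kernel is a vector bundle $E$. The identity $d_xs(x)=0$ shows that $s$ is a section of $E$.

On the total space of $E^\vee$, put $W(x,v)=\langle s(x),v\rangle$, and let $\CC^*$ scale $v$. The critical scheme of $W$ is given by $s(x)=0$ and $v\circ ds=0$. When $x$ corresponds to a sheaf $F$, this says that
\[ v\in\Ext^2(F,F)^\vee=\Hom(F,F\otimes K_S), \]
and the same holds in families. Remove the closed set of critical points which are not stable Higgs sheaves, and restrict to the open set where $\mathrm{Aut}_{R_0}(V)/\CC^*$ has finite stabilizers. Let $A$ be the quotient by this group. Then $T_A|_M=T+E+qE^\vee$, which gives \eqref{eq_Tvir}.
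\end{proof}

We can therefore represent $\Ovir$ by the complex
\[ \mathsf K=q^{-\dim A/2}\bigl[\cO_A\xrightarrow{dW}q\,\Omega^1_A\xrightarrow{dW}q^2\,\Omega^2_A\to\cdots\bigr], \]
placed in degrees $-\dim A,\dots,0$. Let $\phi$ be the mixed Hodge module of vanishing cycles of $W$. It is supported on $M$, so the graded pieces $\gr^F_p\DR(\phi)$ of its de Rham complex are complexes of coherent $\cO_M$-modules \cite{Sa88,Sa90}.

\begin{lemma}\label{lem_hodge}
There is a $\CC^*$-equivariant bounded complex $\cG$ of coherent sheaves on $M$ with the following properties.
\begin{itemize}
\item[i)] $[\cG]=\Ovir$ in equivariant K-theory.
\item[ii)] Forgetting the action, $\cG$ is a finite sum of direct summands of the complexes $\gr^F_p\DR(\phi)$.
\item[iii)] Over $B^\circ$, the scheme $M$ is the relative compactified Jacobian and is smooth. There, $\cG$ has cohomology sheaves $q^{p-g-m/2}\,\Omega^p_M$ in degrees $p-2g-m$.
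\end{itemize}
\end{lemma}

\begin{proof}
Let $\cB=\cO_A[\partial_t]$ be the direct image of $\cO_A$ under the graph of $W$, filtered by the order in $\partial_t$. For $p\gg0$, the complex $\gr^F_p\DR_A(\cB)$ is $\mathsf K$, up to a character. Let $V^\bullet\cB$ be the Kashiwara--Malgrange filtration, indexed so that $\partial_tt-\alpha$ is nilpotent on $\gr_V^\alpha$. We use the following facts from \cite[\S3.2, \S5]{Sa88}. The filtration $F$ is a good filtration on each $\mathcal D_A$-module $\gr_V^\alpha\cB$. Up to shifts of $F$, the sum of these modules over $0\leq\alpha<1$ underlies $\phi$. Finally, the maps
\[ t:F_pV^\alpha\to F_pV^{\alpha+1}\quad(\alpha>0),\qquad
\partial_t:F_p\gr_V^\alpha\to F_{p+1}\gr_V^{\alpha-1}\quad(\alpha<1) \]
are isomorphisms.

On $\gr^F\cB$, the operator $t$ is multiplication by $W$. Hence the cone of $W$ acting on $\gr_p^F\DR_A(V^1)$ is $\gr^F_p\DR_A(V^1/V^2)$. This cone is acyclic for $p\gg0$, since $F$ is good. By Nakayama's lemma, $\gr^F_p\DR_A(V^1)$ is acyclic near $W^{-1}(0)$, which contains $M$. Fix such a $p$, and let $\cG$ be the sum of the complexes $\gr^F_p\DR_A(\gr_V^\alpha\cB)$ for $\alpha<1$, twisted by the same character as $\mathsf K$. Only finitely many of them are nonzero, because each $F_j\cB$ is coherent. All these filtrations are canonical and equivariant, which proves i). The isomorphisms $\partial_t$ give ii).

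Over $B^\circ$, the sheaf $F$ is torsion-free of rank one on an integral curve, and $\Hom(F,F\otimes K_S)=0$ because $K_S\cdot\beta<0$. So $\varphi=0$ and $\Ext^2(F,F)=0$. Thus $M$ is smooth there, and $W$ is Morse--Bott along $M$. The normal bundle of $M$ in $A$ has weights $0$ and $1$, which are perfectly paired by the Hessian, so its determinant is a character. It follows that $\mathsf K$ has the cohomology sheaves listed in iii). Moreover, $\phi$ is a shifted local system of rank one, so $\cG$ has locally free cohomology sheaves of the same ranks. The spectral sequence of the filtration therefore degenerates, which proves iii).
\end{proof}

\subsection{The Fourier transform}\label{sec_fourier}
The map $\pi:M\to B$ need not be proper, so we first cut out $N$ by equations. Let $b\in B$. Choose a very ample curve $Q\subset S$ which meets $C_b$ properly, and trivialize $K_S$ near $Q\cap C_b$. For $d\geq1$, the trace of $\varphi^d$ on $H^0(F|_Q)$ is a function on $M$ over a Zariski neighborhood of $b$. As $Q$ and $d$ vary, these functions detect the nilpotency of $\varphi$. After clearing denominators, we obtain finitely many sections $f_1,\dots,f_r$ of line bundles $\pi^*\cO(k_i)$, homogeneous of degrees $d_i>0$, whose common zero set is $N$. Their values do not change when $F$ is tensored by a line bundle on $C_b$. Their Koszul complex $\Kos$ has class $\pi^*\kappa$, where
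\[ \kappa=\prod_i\bigl(1-q^{-d_i}\cO_B(-k_i)\bigr). \]
The rank $\kappa_0=\prod_i(1-q^{-d_i})$ is nonzero, so $\kappa$ is invertible in $K(B)\otimes\QQ(q^{1/2})$.

From here on, we work in the analytic topology. Put $N_b=N\cap\pi^{-1}(b)$, and trivialize $\cO_B(1)$ near $b$. The map $(\pi,f_1,\dots,f_r)$ has the compact fiber $N_b$ over $(b,0)$. So there are arbitrarily small neighborhoods $Y$ of $N_b$ on which it induces a proper map
\begin{equation}\label{eq_hitchin}
\varpi:Y\longrightarrow\Delta
\end{equation}
to a ball centered at $(b,0)$. The set $Y$ is open and closed in the preimage of $\Delta$. The map $\varpi$ is projective, since $M$ is quasi-projective.

For an open set $U\subset B$ and a line bundle $L$ on $\cC_U$, define a line bundle on $\pi^{-1}(U)$ by
\[ \cP(L)=\det R\Gamma(\FF\otimes L)\otimes\det R\Gamma(\FF)^{-1}. \]
The tautological section of $\fp$ lifts to a class $\xi\in H^1(\fp\times_B\cC,\cO)$. Indeed, the obstruction lies in a sum of copies of $H^2(B,\cO)$ and $H^2(B,\cO(1))$, which vanish. Applying the same formula to $L=\exp(2\pi i\xi)$, we obtain a line bundle $\cP$ on $\fp\times_BM$. For a complex $\cF$ on $M$, its \emph{Fourier transform} is
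\[ \Phi(\cF)=R\,\mathrm{pr}_{\fp*}\bigl(\mathrm{pr}_M^*\cF\otimes\cP\bigr). \]
We put $\cK=\Phi(\cG\otimes\Kos)$. As $N$ is proper, $\cK$ has coherent cohomology on $\fp$. It is graded by the weights of $\CC^*$, which we record by powers of $q$. Its derived restriction to the zero section has class
\begin{equation}\label{eq_zero}
[\cK|_B]=\kappa\cdot\pi_*\Ovir\in K(B)\otimes\QQ(q^{1/2}),
\end{equation}
where $\pi_*$ is defined by localization.

\subsection{Twisting by unitary line bundles}\label{sec_vanishing}
A class $a\in H^1(\cC_U,\ZZ)$ defines flat line bundles $z^a$ on $\cC_U$, for $z\in\CC^*$. Tensoring by them preserves stability. This gives a holomorphic action of $\CC^*$ on $\pi^{-1}(U)$, which preserves $Y$ and the fibers of $\varpi$. We call its restriction to $S^1$ the \emph{circle action of $a$}.

\begin{lemma}\label{lem_flat}
Let $b\in B$ and $\vartheta\in H^1(C_b,\RR)$. Near $N_b$, the line bundle $\cP(e^{2\pi i\vartheta})$ comes from a unitary local system. For $a\in H^1(C_b,\ZZ)$, the holonomy of this local system along the orbits of the circle action of $a$ is $e^{\pm2\pi i\langle\vartheta,a\rangle}$.
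\end{lemma}

\begin{proof}
We first check that $\cP(L\otimes L')\simeq\cP(L)\otimes\cP(L')$ after shrinking $U$. Write $L=\cO(Z_1-Z_2)$, where the $Z_i$ are Cartier divisors on $\cC_U$ which are finite over $U$. Then $\cP(L\otimes L')\otimes\cP(L')^{-1}$ is the ratio of the determinants of the direct images of $(\FF\otimes L\otimes L')|_{Z_1}$ and $(\FF\otimes L')|_{Z_2}$. It does not depend on $L'$, which is trivial on the $Z_i$ when $U$ is small.

It is therefore enough to treat $\cP(z^{c})$, for $c\in H^1(C_b,\ZZ)$. As $z$ varies, this is a line bundle on $\CC^*\times Y$ which is trivial at $z=1$. Its first Chern class is thus that of the family of flat bundles $z^{c_M}$, for a unique $c_M\in H^1(Y,\ZZ)$. Hence
\[ \cP(z^c)\otimes z^{-c_M}=\exp(2\pi i\zeta),\qquad\zeta\in H^1(\CC^*\times Y,\cO),\qquad\zeta_1=0, \]
where $\zeta_z$ denotes the restriction of $\zeta$ to $\{z\}\times Y$.

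Restrict to an infinitesimal neighborhood $N'$ of $N_b$. By multiplicativity, $\zeta_{zz'}-\zeta_z-\zeta_{z'}$ lies in the image of $H^1(N_b,\ZZ)$. This image is a countable subset of the finite-dimensional space $H^1(N',\cO)$, so the expression vanishes by continuity. Thus $z\mapsto\zeta_z|_{N'}$ is a holomorphic homomorphism from $\CC^*$ to a vector space, and so it is zero. By the theorem on formal functions for $\varpi$, each $\zeta_z$ vanishes near $N_b$. This proves that $\cP(z^c)\simeq z^{c_M}$ near $N_b$.

Finally, let $(F,\varphi)\in N_b$. Up to sign, the value of $c_M$ on its orbit under the circle action of $a$ is the degree of $\det R\Gamma(F\otimes z^c\otimes w^a)$ on the torus $|z|=|w|=1$. This degree is additive in $F$, and is zero for sheaves of finite length. For a line bundle on a component $\tC_i$ of $\tC_b$, it is $\pm\int_{\tC_i}c\cup a$, with a universal sign, by the formula for the class of the theta divisor. The degree is therefore $\pm\langle c,a\rangle$.
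\end{proof}

\begin{lemma}\label{lem_monodromic}
Every subquotient of the perverse sheaf underlying $\phi$ is locally constant along the circle action of $a$.
\end{lemma}

\begin{proof}
Up to sign, the pointwise Euler characteristic of $\phi$ is the Behrend function of $M$ \cite{Be}. This function only depends on the local analytic structure of $M$ \cite[\S4.1]{JS}. Write it uniquely as $\sum c_j\,\mathrm{Eu}(Z_j)$, a combination of local Euler obstructions with $c_j\neq0$. By uniqueness, a connected group of automorphisms of $\pi^{-1}(U)$ preserves each $Z_j$.

The characteristic cycle of a perverse sheaf is effective and is determined by its pointwise Euler characteristic. So, in a chart of $A$, the singular supports of $\phi$ and of its subquotients lie in the union of the conormal varieties of the $Z_j$. The vector field generating the action extends locally to $A$, and is tangent to the $Z_j$. It is therefore annihilated by these singular supports. The result follows from \cite[Proposition 5.4.5]{KS}, applied to the pullback by the flow.
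\end{proof}

\begin{theorem}\label{thm_vanishing}
For all sufficiently small $\varepsilon>0$ and all $b\in B'\setminus O$, the point $\varepsilon\sigma(b)$ is not in the support of $\cK$.
\end{theorem}

\begin{proof}
By \eqref{eq_pairing} and compactness, it suffices to consider $b$ in a compact subset of an open set $U$, on which $\langle\theta(b),a\rangle\neq0$ for a fixed $a\in H^1(\cC_U,\ZZ)$. Let $\psi=\gr^W\phi$ be the sum of the pure graded pieces of the weight filtration. By Lemma \ref{lem_monodromic}, parallel transport around the orbits of $a$ defines an automorphism of the perverse sheaf $\psi$. It has finitely many eigenvalues $\lambda$ near the part of $N$ lying over our compact set. For small $\varepsilon>0$, we have
\begin{equation}\label{eq_eigen}
\lambda\,e^{\pm2\pi i\varepsilon\langle\theta(b),a\rangle}\neq1
\end{equation}
for all these $\lambda$ and $b$.

Fix $b$, and let $\mathbb L$ be the unitary local system given by Lemma \ref{lem_flat} for $\vartheta=\varepsilon\theta(b)$. Choose $Y$ in \eqref{eq_hitchin} so small that $\mathbb L$ is defined on $Y$. By \eqref{eq_eigen}, the monodromy of $\psi\otimes\mathbb L$ around any orbit has no eigenvalue $1$. So its cohomology on every orbit vanishes. As $\varpi$ factors through $Y/S^1$, we obtain $R\varpi_*(\psi\otimes\mathbb L)=0$ as a constructible complex. The direct image of the underlying $\mathcal D$-module is then zero as well.

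The twist of a polarizable Hodge module by a unitary local system of rank one is a polarizable complex Hodge module \cite{PPS}. By Saito's theorem, its filtered direct image under a projective morphism is strict, and $\gr^F\DR$ commutes with this direct image \cite[Th\'eor\`eme 5.3.1 and \S2.3.7]{Sa88}. Therefore
\[ R\varpi_*\bigl(\gr_p^F\DR(\psi)\otimes\mathbb L\bigr)=0\qquad\text{for all }p. \]
The same vanishing holds for $\phi$, by the weight filtration, and for $\cG$, by Lemma \ref{lem_hodge} ii). It also holds for $\cG\otimes\Kos$, since the terms of $\Kos$ are trivial bundles on $Y$. Taking the stalk at $(b,0)$ gives
\[ R\Gamma\bigl(N_b,\ \cG\otimes\Kos\otimes\,\cP(e^{2\pi i\vartheta})\bigr)=0, \]
where we take germs of sections along $N_b$.

The constant class $\vartheta$ defines a holomorphic section of $\fp$ near $b$, which passes through $\varepsilon\sigma(b)$. The complex above is the stalk at $b$ of the derived restriction of $\cK$ to this section. By Nakayama's lemma, $\cK$ is acyclic near $\varepsilon\sigma(b)$.
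\end{proof}

\section{Refined BPS invariants from Severi cycles}

In \S\ref{sec_integral}, we compute the cycle of the Fourier transform over integral curves. We complete the proofs of the main results in \S\ref{sec_end}, and give examples in \S\ref{sec_examples}.

\subsection{The Fourier transform over integral curves}\label{sec_integral}
For a complex with coherent cohomology supported in codimension at least $g$, let $\cyc$ denote the alternating sum of the codimension $g$ cycles of its cohomology sheaves. The Chern character with supports of such a complex vanishes in codimension less than $g$. In codimension $g$, it is the class of $\cyc$ \cite{AH}.

We use two results of Arinkin on the compactified Jacobian $\Jbar$ of a family of integral planar curves of arithmetic genus $g$. They are stated on the relative Jacobian $\Pic^0$, and we pull them back to $\fp$ by the exponential map.
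\begin{itemize}
\item[(A1)] The Fourier transform of $\cO_{\Jbar}$ is a line bundle on the zero section of $\Pic^0$, placed in degree $g$ \cite[\S5]{Ar}.
\item[(A2)] If $\cF$ is a $\Pic^0$-equivariant coherent sheaf, the support of its Fourier transform meets the Jacobian of a curve of geometric genus $h$ in dimension at most $g-h$.
\end{itemize}
Statement (A2) is proved in \cite[\S2]{Ar} for $\cF=\cO$, and the proof applies in general. Indeed, $\cP(L)$ defines a commutative extension of the Jacobian by $\mathbb G_m$. This extension acts on the cohomology of $\cF'\otimes\cP(L)$, for each cohomology sheaf $\cF'$ of the derived restriction of $\cF$ to the fiber. If this cohomology is nonzero, an eigenvector splits the extension. Then $L$ is trivial on the smooth locus of the curve, which leaves countably many possibilities for its pullback to the normalization.

By (A2) and Lemma \ref{lem_dim}, the complexes $\Phi(\Omega_M^p)$ over $B^\circ$ are supported in codimension at least $g$.

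\begin{proposition}\label{prop_cycle}
In a neighborhood of the zero section of $\fp|_{B^\circ}$, we have
\[ \cyc\Phi(\lambda_{-q}\Omega_M)=\sum_h(-1)^h(1-q)^{2h+m}q^{g-h}\,\Lambda_h. \]
\end{proposition}

\begin{proof}
The statement is local on $B^\circ$. \'Etale locally, embed $B^\circ$ with some codimension $c$ in the smooth base $\fB$ of a versal family of integral planar curves. The compactified Jacobian $\Jbar\to\fB$ has smooth total space \cite{FGS}, of dimension $n=2g+m+c$. The space $\widetilde V_h\to\fB$ of genus $h$ normalizations of the fibers is smooth of dimension $\dim\fB-(g-h)$, and the general curve of each of its components is nodal. Moreover,
\begin{equation}\label{eq_fiberproduct}
\widetilde V_h\times_\fB B^\circ=V_h
\end{equation}
as schemes, because a deformation of a parametrized plane curve determines a flat deformation of its image. For these facts, see \cite{DH} and \cite[Chapter II, \S2]{GLS}. Let $\Lambda_h^\fB$ be the Severi cycles of the versal family, defined using $\widetilde V_h$. We first prove that, near the zero section,
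\begin{equation}\label{eq_versal}
\cyc\Phi(\lambda_{-q}\Omega_{\Jbar})=\sum_h(-1)^h(1-q)^{n-2(g-h)}q^{g-h}\,\Lambda^\fB_h.
\end{equation}

\emph{Step 1: nodal curves.} By (A2), every codimension $g$ component of the support dominates a component of the image of some $\widetilde V_h$. So we can compute the cycle on $\Pic^0$ over a neighborhood of a nodal curve. For a set $I$ of nodes, let $\fB_I$ be the locus where these nodes persist. Let $\cC_I\to\fB_I$ be the partial normalization at these nodes, and let $\Jbar_I$ be its compactified Jacobian, of dimension $n-2|I|$.

The preimage of the discriminant is a normal crossing divisor in $\Jbar$. Its strata are indexed by pairs $J\subset I$, where $J$ is the set of nodes at which the sheaf is not locally free. The normalization $Z_{I,J}$ of the closure of a stratum is a $(\PP^1)^{I\setminus J}$-bundle over $\Jbar_I$, which records the gluing at the nodes of $I\setminus J$. Let $\partial$ be its boundary divisor. Filter $\Omega^p_{\Jbar}$ by the subsheaves of forms whose pullbacks to all strata of a given codimension vanish. The graded pieces are sums of the direct images of the sheaves
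\[ \Omega^p_{Z_{I,J}}(\log\partial)(-\partial). \]
The bundle $\Omega^1_{Z_{I,J}}(\log\partial)$ has rank $n-|I|-|J|$. It is an extension of bundles pulled back from $\fB_I$, since the action of the Jacobian trivializes the relative logarithmic tangent bundle. Up to a line bundle from $\fB_I$, the sheaf $\cO(-\partial)$ is the relative dualizing sheaf of $Z_{I,J}\to\Jbar_I$, whose direct image is $\cO_{\Jbar_I}$ in degree $|I\setminus J|$. Finally, up to a line bundle from $\Pic^0$, the restriction of $\cP$ to $Z_{I,J}$ is the pullback of the corresponding line bundle for $\cC_I$.

We can now apply (A1) to $\cC_I$, which has arithmetic genus $h=g-|I|$. The strata with a given $I$ contribute the kernel of $\Pic^0|_{\fB_I}\to\Pic^0(\cC_I/\fB_I)$, with coefficient
\[ (-1)^h\sum_{J\subset I}(-1)^{|I\setminus J|}(1-q)^{n-|I|-|J|}=(-1)^h(1-q)^{n-2|I|}q^{|I|}. \]
Near the zero section, the closure of the union of these kernels is the image of $\Lambda_h^\fB$ under the exponential map. To see this, note that the space of genus $h$ stable maps $f$ of degree one to the fibers is proper over $\fB$. On this space, the exponential map of $\EE^\vee$ is injective near the zero section. So, for $\xi$ small, locally uniformly on $\fB$, the line bundle $f^*\exp(2\pi i\xi)$ is trivial only if $f^*\xi=0$. This proves \eqref{eq_versal}.

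\emph{Step 2: restriction to $B^\circ$.} The conormal sequence of $M\subset\Jbar$ is equivariant, and gives
\[ \lambda_{-q}\Omega_{\Jbar}|_M=(1-q)^c\,\lambda_{-q}\Omega_M . \]
The Fourier transform and the Chern character with supports commute with restriction, and all supports still have codimension at least $g$ over $B^\circ$. So it remains to show that the pullback of $\Lambda_h^\fB$ is $\Lambda_h$.

This pullback is supported in $\Lambda$. Let $(b,\xi)$ be a general point of $\Lambda(\alpha)$, for a component $\alpha$ of $V_{h'}$. If $(b,\xi)$ lies on $\Lambda_h^\fB$, it is the limit of a one-parameter family $(b_t,\xi_t)$ with $\xi_t\in\Lambda_{b_t}$ and $h(b_t)=h$. After a base change, the normalizations have a stable limit, and the whole family lifts to the torsors $X_{\xi_t}$. Lemma \ref{lem_lift} then gives $h=h'$.

If $h=h'$, all curves near $b$ have geometric genus at least $h$, so $\widetilde V_h\to\fB$ is finite near $b$. There, $\Lambda^\fB_h$ is the pushforward of a vector bundle over $\widetilde V_h$. By \eqref{eq_fiberproduct} and Lemma \ref{lem_dim}, the equations of $B^\circ$ form a regular sequence on $\widetilde V_h$ which cuts out $V_h$. The pullback therefore has multiplicity $\mu_\alpha$ along $\Lambda(\alpha)$.
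\end{proof}

\subsection{Proof of the main results}\label{sec_end}

\begin{theorem}\label{thm_sheaf}
For an admissible surface $S$, we have
\[ \Omega_\beta^{K_S}(q)=\sum_hn_h(-1)^h(q-2+q^{-1})^h. \]
\end{theorem}

\begin{proof}
Choose $\varepsilon>0$ so small that Theorem \ref{thm_vanishing} holds, and that $\varepsilon\sigma(\overline O)$ lies in the neighborhood of Proposition \ref{prop_cycle}. By \eqref{eq_zero} and homotopy invariance,
\[ \ch\bigl(\kappa\cdot\pi_*\Ovir\bigr)\big|_{B'}=(\varepsilon\sigma)^*\ch(\cK). \]
By Theorem \ref{thm_vanishing}, the right-hand side comes from a class with compact support in $O$, namely the pullback of the Chern character with supports. If $B^\circ=\emptyset$, this class is zero. Then $\eta^m\ch(\pi_*\Ovir)=0$, and $\Omega_\beta^{K_S}(q)=0$ by \eqref{eq_tau}.

Otherwise, $B'\simeq\PP^g$. By Lemma \ref{lem_hodge} iii), the complex $\cK$ is supported in codimension at least $g$ over $B^\circ$. By Proposition \ref{prop_cycle}, near the zero section we have
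\begin{align*}
\cyc\cK&=\kappa_0\,(-1)^mq^{-g-m/2}\sum_h(-1)^h(1-q)^{2h+m}q^{g-h}\,\Lambda_h\\
&=\kappa_0\,(q^{1/2}-q^{-1/2})^m\sum_h(-1)^h(q-2+q^{-1})^h\,\Lambda_h.
\end{align*}
Pulling back by $\varepsilon\sigma$ and dividing by $\ch\kappa$, we obtain
\[ \ch(\pi_*\Ovir)=(q^{1/2}-q^{-1/2})^m\Bigl(\sum_hn_h(-1)^h(q-2+q^{-1})^h\Bigr)\eta^g+O(\eta^{g+1}). \]
The result follows from \eqref{eq_tau} and the Riemann--Roch theorem on $B\simeq\PP^{g+m}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_A} and \ref{thm_C}]
Theorem \ref{thm_C} is the combination of Theorems \ref{thm_gw} and \ref{thm_sheaf}. It gives Theorem \ref{thm_A} for admissible surfaces, and hence for all surfaces by Proposition \ref{prop_reduction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_B}]
Since $-K_S$ is ample, every stable Higgs sheaf has $\varphi=0$ and $\Ext^2(F,F)=0$. So $M$ is smooth and projective, and \eqref{eq_smooth} holds. By Bertini's theorem, $Z_\beta$ is smooth of dimension $2g$, or empty. Its conormal bundle is the sum of $m$ copies of $\cH_p^{-1}$. The insertion
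\[ \tau(p)=-q^{1/2}\,\frac{1-\cH_p^{-1}}{1-q\,\cH_p^{-1}} \]
is of the form \eqref{eq_tau}. With this insertion, the conormal sequence gives $\Omega^{K_S}_\beta(q)=q^{-g}\chi_{-q}(Z_\beta)$, and we conclude by Theorem \ref{thm_A}.
\end{proof}

\subsection{Examples}\label{sec_examples}

\begin{example}
Let $S=\PP^2$ and $\beta=3H$. Then $B'$ is a pencil of cubics and $\fp=\cO(-1)$. The cycle $\Lambda_1$ is the zero section, so $n_1=-1$. Over $B'$, the cycle $\Lambda_0$ consists of the fibers over the $12$ nodal cubics, so $n_0=12$. Theorem \ref{thm_C} gives $q^{-1}+10+q$. This is the normalized Hirzebruch genus of $Z_\beta$, which is a rational elliptic surface.
\end{example}

\begin{example}
Let $S=\PP^2$ and $\beta=4H$. Then $B'=\PP^3$ and $\fp=\cO(-1)^3$, so $n_3=-1$. The pairs formed by a quartic and a singular point have class $(\eta+3H)^3$ in $B'\times\PP^2$. On this locus, the adjoint forms are the kernel of the evaluation map $\cO(\eta)^3\to\cO(\eta+H)$. Hence
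\[ n_2=\int_{\PP^3\times\PP^2}(\eta+3H)^3(\eta^2-\eta H+H^2)=27-9+1=19. \]
The polynomial in Theorem \ref{thm_C} therefore begins with $q^3+13q^2$, as does the Block--G\"ottsche polynomial of plane quartics.
\end{example}

\begin{example}
Let $S$ be a cubic surface and $\beta=-2K_S$, so that $g=4$ and $m=5$. By Corollary \ref{cor_B} and the calculation in \cite[\S5.2]{AB}, the $8$-fold $Z_\beta$ satisfies
\[ \chi_{-q}(Z_\beta)=1+13q+100q^2+547q^3+1918q^4+547q^5+100q^6+13q^7+q^8. \]
Its Euler characteristic is the number $3240$ of complex rational curves through $5$ points, and its signature is the Welschinger invariant $1000$.
\end{example}

\end{document}
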